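# Lattice spheres as p-adic cones: critical eigenfunction bounds and a sharp convolution inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bourgain's discrete restriction conjecture for the sphere $|a|^2=m$ in dimensions three and four, including the critical exponent, whenever the radical of $m$ is $m^{o(1)}$. This covers the powers of any fixed prime. For every $m$, we prove a sharp $\ell^{3/2}\to\ell^3$ convolution inequality for spheres in $\mathbb Z^4$. It gives the optimal $\ell^p$-improving range for discrete spherical averages in dimension four. It also gives additive energy bounds whose exponents approach the conjectured ones as the order of the energy grows.

## 1. Introduction

Let $S_{d,m}=\{a\in\mathbb Z^d:|a|^2=m\}$ and $e(t)=e^{2\pi it}$. The Laplace eigenfunctions on $\mathbb T^d$ with eigenvalue $4\pi^2m$ are the functions
$$f(x)=\sum_{a\in S_{d,m}}c_a\,e(a\cdot x).$$
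Bourgain's discrete restriction conjecture [B] states that, for $d\ge3$ and $2\le r\le\infty$,
$$\|f\|_r\ll_\varepsilon m^\varepsilon\big(1+m^{\frac{d-2}4-\frac d{2r}}\big)\|f\|_2. \tag{1}$$
Since $|S_{d,m}|\ll m^{d/2-1+\varepsilon}$, the conjecture follows from its critical case $r=2d/(d-2)$.

Let $E_s(A)$ count the solutions of $a_1+\dots+a_s=a_{s+1}+\dots+a_{2s}$ in $A$. The critical case implies
$$
\begin{aligned}
E_s(A)&\ll m^\varepsilon|A|^{2s-3}&&(A\subset S_{3,m},\ s\ge3),\\
E_s(A)&\ll m^\varepsilon|A|^{2s-2}&&(A\subset S_{4,m},\ s\ge2).
\end{aligned}\tag{2}
$$
These are the conjectures that motivate Mudgal's paper [M].

### Previous results

The best earlier results known to me are the following.

- **Eigenfunctions.** Bourgain and Demeter [BD2] proved (1) for $r\le 2(d+1)/(d-1)$, and for $r\ge2(d-1)/(d-3)$ when $d\ge4$. At the critical exponent, interpolation leaves a loss of $m^{1/12}$ for $d=3$ and $m^{1/16}$ for $d=4$. Pezzi [P] removed the factor $m^\varepsilon$ for $d\ge5$ and $r>2d/(d-4)$.
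- **Energies in dimension four.** Bourgain and Demeter [BD1] proved $E_2(A)\ll m^\varepsilon|A|^{7/3}$, and $E_2(S_{4,m})\ll m^{2+\varepsilon}$ for the full sphere. Mudgal [M] lowered $7/3$ by $1/2766$. His exponents for $E_s$ all exceed $2s-2+1/6$.
- **Energies in dimension three.** Here $E_3(A)\ll m^\varepsilon|A|^{11/3}$ by [BM, M]. Jing and Wu [JW] proved $E_2(A)\ll|A|^{2+\varepsilon}$ for arbitrary finite subsets of a sphere in $\mathbb R^3$.
- **Spherical averages.** Hughes [H] and Kesler and Lacey [KL] proved estimate (3) below for $5/3\le\alpha\le2$.

### New results

Let $\operatorname{rad}(m)$ be the product of the distinct primes dividing $m$.

**Theorem 1.** *Let $(d,r)=(3,6)$ or $(4,4)$. For each $\varepsilon>0$ there is $C=C(\varepsilon)$ such that, for every $m\ge1$ and every eigenfunction $f$ as above,*
$$\|f\|_{L^r(\mathbb T^d)}\le C\,m^\varepsilon\operatorname{rad}(m)^C\,\|f\|_{L^2(\mathbb T^d)}.$$
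*Hence, for $d=3,4$, conjectures (1) and (2) hold in full along every sequence with $\operatorname{rad}(m)=m^{o(1)}$.*

Examples are $m=3^k$, where $|S_{d,m}|=m^{d/2-1+o(1)}$, and all integers composed of primes from a fixed finite set. To my knowledge, the critical estimate was not previously known along any sequence of spheres carrying a positive power of $m$ lattice points.

The next two theorems hold for every $m$.

**Theorem 2.** *If $h$ is supported on $S_{4,m}$ and $g\in\ell^{3/2}(\mathbb Z^4)$, then*
$$\|h*g\|_{3}\ll_\varepsilon m^\varepsilon\|h\|_{3}\|g\|_{3/2}.$$

For odd $m$ we have $|S_{4,m}|=m^{1+o(1)}$. Take $h=|S_{4,m}|^{-1}1_{S_{4,m}}$ and interpolate with the trivial $\ell^2$ bound. The spherical average $\mathcal A_mg=h*g$ then satisfies
$$\|\mathcal A_mg\|_{\alpha'}\ll_\varepsilon m^{-2(2/\alpha-1)+\varepsilon}\|g\|_\alpha\qquad(3/2\le\alpha\le2), \tag{3}$$
where $\alpha'$ is the dual exponent. The indicator of a ball shows that the power of $m$ is optimal, up to $\varepsilon$. A point mass shows that the range of $\alpha$ is optimal.

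**Theorem 3.** *For $A\subset S_{4,m}$ and $s\ge2$,*
$$E_s(A)\ll_{s,\varepsilon}m^\varepsilon|A|^{\,2s-2+\frac4{15}\cdot2^{2-s}}.$$

This improves the main theorem of [M] for every $s$ and removes its limiting loss of $1/6$. We do not prove (1) or (2) for all $m$. In particular, Theorem 1 gives nothing when $m$ is prime.

### Method

If $p^k\mid m$, then modulo $p^k$ the sphere is a cone. A cone in dimension $d$ decouples like a paraboloid in dimension $d-1$, whose critical exponent is exactly $2d/(d-2)$. On a flat piece of the cone, all squared distances are divisible by $p^k$. After treating every prime, we reach a set whose squared distances are essentially multiples of $m$. Such a set has very few points.

The passage from cone to paraboloid follows Pramanik and Seeger [PS]. Section 3 adapts the arguments of Bourgain–Guth [BG] and Bourgain–Demeter [BD2], using anisotropic pieces as in Guth–Maldague–Oh [GMO]; see [L] for background on $p$-adic decoupling. For Theorem 2 we remove the dependence on $\operatorname{rad}(m)$ through the geometry of lines over $\mathbb F_p$, in the spirit of Rudnev [R] and de Zeeuw [Z]. Section 6 borrows a partitioning step from [JW].

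## 2. Reduction to two local statements

For finite $A\subset\mathbb Z^d$, let $\Lambda_r(A)$ be the least constant in $\|f\|_r\le\Lambda_r(A)\|f\|_2$ for $\widehat f$ supported on $A$. Let $B(A)$ be the least constant in $\|h*g\|_3\le B(A)\|h\|_3\|g\|_{3/2}$ for $h$ supported on $A$. By duality,
$$B(A)=\sup\sum_{x,y}h(x-y)f(x)g(y), \tag{4}$$
where $h,f,g\ge0$ are finitely supported, $\operatorname{supp}h\subset A$, and $\|h\|_3=\|f\|_{3/2}=\|g\|_{3/2}=1$.

If $A$ lies in a subgroup $\Gamma$, we may restrict $f$ and $g$ to $\Gamma$. Indeed, convolution with $h$ acts separately on the cosets of $\Gamma$, and $3\ge3/2$.

Write $\mathcal N$ for $\Lambda_6$ when $d=3$, and for either $\Lambda_4$ or $B$ when $d=4$. It is monotone, subadditive under unions, invariant under integer dilations, and at most $|A|$. Put $n=d-2$ and
$$q(t)=t^2\quad(n=1),\qquad q(t)=t_1t_2\quad(n=2).$$

**Proposition 4.** *For each $\varepsilon>0$ there is an integer $L\ge2$ with the following property. Let $p$ be an odd prime, let $A\subset\mathbb Z^d$ be finite and nonempty, and let $\psi=(t,z):\mathbb Z^d\to\mathbb Q_p^n\times\mathbb Q_p$ be a homomorphism such that*
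$$\psi(a)\in\mathbb Z_p^{n+1},\qquad z(a)\equiv q(t(a))\pmod{p^L}\qquad(a\in A).$$
*Then there are $1\le j\le L/2$ and $A'\subset A$ such that one coordinate of $t$ is constant modulo $p^j$ on $A'$, and*
$$\mathcal N(A)\le p^{\varepsilon j}\mathcal N(A').$$

A *null plane* in $M_2(\mathbb F_p)$ is a space $\{X:X\lambda=0\}$ or $\{X:\lambda^TX=0\}$ with $\lambda\ne0$. These are the maximal subspaces on which the determinant vanishes.

**Proposition 5.** *Let $p$ be an odd prime, $\Gamma$ a subgroup of $\mathbb Z^4$, and $\pi:\Gamma\to M_2(\mathbb F_p)$ a homomorphism. Let $A\subset\Gamma$ be finite and nonempty, with $\pi(a)$ of rank one for every $a\in A$. Then*
$$B(A)\ll(\log p)^3\max_{W\text{ null plane}}B(A\cap\pi^{-1}W).$$

We first deduce Theorems 1 and 2 from these propositions.

The set $S_{d,m}$ is the union, over $l^2\mid m$, of the $l$-fold dilates of the primitive vectors of $S_{d,m/l^2}$. There are $O(m^\varepsilon)$ such $l$. So it suffices to bound $\mathcal N(A)$ when $A\subset S_{d,m}$ consists of primitive vectors. In that case $8\nmid m$.

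Let $p$ be odd and $p^k\|m$, with $k\ge1$. A *chart of depth $i$* for $A$ is a linear map
$$\phi=(w,t,z):\mathbb Q_p^d\to\mathbb Q_p\times\mathbb Q_p^n\times\mathbb Q_p$$
such that $\phi(A)\subset\mathbb Z_p^d\setminus p\mathbb Z_p^d$ and, for some unit $u\in\mathbb Z_p^\times$,
$$w(x)z(x)-q(t(x))=up^{-i}\,x\cdot x\qquad\text{for all }x.$$
If $A$ has such a chart, then $p^i$ divides $|a-a'|^2$ for all $a,a'\in A$.

There is a chart of depth zero in $GL_d(\mathbb Z_p)$. This is because unimodular quadratic forms over $\mathbb Z_p$ are classified by rank and discriminant, and both forms here have square discriminant.

**Lemma 6.** *With $L$ as in Proposition 4, some $A'\subset A$ has a chart of depth greater than $k-L$ and satisfies $\mathcal N(A)\le p^{dL+\varepsilon k}\mathcal N(A')$.*

*Proof.* At a cost of $p^{dL}$, assume that $A$ lies in one residue class modulo $p^L$. In the initial chart, $\phi(a)$ is nonzero modulo $p$ and satisfies $wz\equiv q(t)\pmod p$. After permuting coordinates and multiplying by a unit, we may therefore assume that $w\equiv1\pmod{p^L}$ on $A$. The coordinate $w$ will not change again.

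Suppose the current depth is $i\le k-L$. Then $z\equiv q(t)\pmod{p^L}$ on $A$, so we may pass to the subset given by Proposition 4, at a cost of $p^{\varepsilon j}$.

If $n=1$ and $t\equiv c\pmod{p^j}$ on this subset, use the new coordinates
$$\Big(w,\ \frac{t-cw}{p^j},\ \frac{z-2ct+c^2w}{p^{2j}}\Big).$$
If $n=2$ and, say, $t_1\equiv c\pmod{p^j}$, use
$$\Big(w,\ \frac{t_1-cw}{p^j},\ t_2,\ \frac{z-ct_2}{p^j}\Big).$$
These are integral on the subset because $2j\le L$. They form a chart of depth $i+2j$ or $i+j$ respectively, which is at most $k$. Repeat until the depth exceeds $k-L$. The values of $j$ sum to at most $k$. ∎

**Proof of Theorem 1.** Apply Lemma 6 successively at all odd primes dividing $m$. We obtain $A'\subset A$ with
$$\Lambda_r(A)\le m^\varepsilon\operatorname{rad}(m)^{dL}\Lambda_r(A').$$
The divisibility of squared distances passes to subsets. Hence distinct $a,a'\in A'$ satisfy $|a-a'|^2\ge m/(4\operatorname{rad}(m)^L)$. Since $A'$ lies in a ball of radius $\sqrt m$, we have $\Lambda_r(A')\le|A'|\ll\operatorname{rad}(m)^{dL/2}$. ∎

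**Proof of Theorem 2.** Choose $p_0=p_0(\varepsilon)\ge2$ so that the loss in Proposition 5 is at most $p^\varepsilon$ for $p>p_0$. At odd primes $p\le p_0$, use Lemma 6.

At a prime $p>p_0$, regard a chart as the matrix
$$\phi=\begin{pmatrix}w&t_1\\t_2&z\end{pmatrix}.$$
At depth $i<k$, each $\phi(a)$ has rank one modulo $p$. Apply Proposition 5, with $\Gamma$ generated by $A$ and $\pi=\phi\bmod p$. At a cost of $p^\varepsilon$, we may assume that $\pi(A)$ lies in a null plane. After multiplying $\phi$ on the appropriate side by an element of $SL_2(\mathbb Z_p)$, one row or column is divisible by $p$ throughout $A$. Dividing it by $p$ gives a chart of depth $i+1$. We thus reach depth $k$ at a cost of $p^{\varepsilon k}$.

The total cost over all primes is $O_\varepsilon(m^\varepsilon)$. Distinct points of the final set satisfy $|a-a'|^2\gg_\varepsilon m$, so it has $O_\varepsilon(1)$ points. ∎

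## 3. Proof of Proposition 4 for $\Lambda_r$

We use a $p$-adic version of Guth's proof [G] of the multilinear Kakeya inequality. Haar measure on $\mathbb Z_p^{n+1}$ has mass one.

**Lemma 7.** *Suppose $\nu_0,\dots,\nu_n\in\mathbb Z_p^{n+1}$ have determinant nonzero modulo $p^c$. Let $F_l$ be a finite sum of nonnegative locally constant functions on $\mathbb Z_p^{n+1}$, each invariant under translation by $\mathbb Z_p\nu$ for some $\nu\equiv\nu_l\pmod{p^c}$. Then*
$$\int\prod_{l=0}^nF_l^{1/n}\le p^{2c}\prod_{l=0}^n\Big(\int F_l\Big)^{1/n}.$$

*Proof.* The lattice $V=\sum_l\mathbb Z_p\nu_l$ has index at most $p^{c-1}$. So each direction $\nu$ occurring in $F_l$ lies in $\nu_l+pV$.

Let $F_l^{(i)}$ be the average of $F_l$ over cosets of $p^iV$. Then $F_l^{(i+1)}$ is invariant under $p^i\nu_l$. The Loomis–Whitney inequality on $p^iV/p^{i+1}V\cong\mathbb F_p^{n+1}$ gives
$$\int\prod_l(F_l^{(i+1)})^{1/n}\le\int\prod_l(F_l^{(i)})^{1/n}.$$
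Finally, $F_l^{(i)}=F_l$ for large $i$, and $F_l^{(0)}\le p^c\int F_l$. ∎

Choose integers $b$ and $T$ with $3^{-4\varepsilon b}\le1/8$ and $T>11/\varepsilon$. Put $L=2^{T+1}b$, and suppose that the conclusion of Proposition 4 fails.

Write $\Lambda=\Lambda_r(A)$. Choose $f$ with frequencies in $A$ such that $\|f\|_2=1$ and $\|f\|_r=\Lambda$. Since $r$ is even, we may take its coefficients to be nonnegative. For $\sigma\subset A$, let $f_\sigma$ be the part of $f$ with frequencies in $\sigma$.

Suppose $A$ is partitioned into sets $\sigma$, on each of which a coordinate of $t$ is constant modulo $p^j$. If $1\le j\le L/2$, our assumption gives
$$\sum_\sigma\|f_\sigma\|_r^2\le p^{-2\varepsilon j}\Lambda^2. \tag{5}$$

A *$j$-cap* is a nonempty fibre of $t\bmod p^j$ in $A$. Put $\nu(t)=(-\nabla q(t),1)$. If $a,a'$ lie in one $j$-cap and $2j\le L$, then
$$\nu(t(a'))\cdot(\psi(a)-\psi(a'))\equiv q(t(a)-t(a'))\equiv0\pmod{p^{2j}}. \tag{6}$$
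Call $2b$-caps $\omega_0,\dots,\omega_n$ *transverse* if their vectors $\nu(t)$ have determinant nonzero modulo $p^{2b}$.

### Step 1: finding transverse caps

Expand $\Lambda^r=\int|f|^r$ as a sum of nonnegative terms indexed by additive $r$-tuples. We claim that tuples containing points from $n+1$ transverse caps contribute at least $\Lambda^r/2$.

If $n=1$, any two distinct $2b$-caps are transverse. By (5), the tuples lying in a single cap contribute at most $p^{-12\varepsilon b}\Lambda^6\le\Lambda^6/2$.

If $n=2$, let $a_1+a_2=a_3+a_4$, and put $u=t(a_3)-t(a_1)$ and $v=t(a_4)-t(a_1)$. The last coordinate of $\psi$ gives
$$u_1v_2+u_2v_1\equiv0\pmod{p^L}.$$
If the caps of $a_1,a_3,a_4$ are not transverse, then $p^{2b}\mid u_1v_2-u_2v_1$. Since $p$ is odd, $p^{2b}$ divides both $u_1v_2$ and $u_2v_1$. So, modulo $p^b$, one of the following holds:
$$u_1\equiv v_1\equiv0,\qquad u_2\equiv v_2\equiv0,\qquad u\equiv0,\qquad v\equiv0.$$
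Each of the first two cases contributes $\sum_\sigma\|f_\sigma\|_4^4$, where $\sigma$ runs over the fibres of one coordinate of $t$ modulo $p^b$. Each of the last two contributes $\int(\sum_\tau|f_\tau|^2)^2$, where $\tau$ runs over the $b$-caps. By (5) and Minkowski's inequality, the total is at most $4p^{-4\varepsilon b}\Lambda^4\le\Lambda^4/2$. This proves the claim.

There are at most $p^{16b}$ $r$-tuples of $2b$-caps, and $\|f_\omega\|_r\le\Lambda$ for each cap. By Hölder's inequality, some transverse caps satisfy
$$\Big\|\prod_{l=0}^n|f_{\omega_l}|^{1/(n+1)}\Big\|_r\ge p^{-9b}\Lambda. \tag{7}$$

### Step 2: a recursion

For $j\ge2b$, with $\tau$ running over $j$-caps, define
$$G_{l,j}=\sum_{\tau\subset\omega_l}|f_\tau|^2,\qquad M_j=\Big\|\prod_lG_{l,j}^{1/(2n+2)}\Big\|_r,\qquad D_j^2=\sum_\tau\|f_\tau\|_r^2.$$
Then $M_j\le D_j\le\Lambda$. We prove that
$$M_j\le p^bM_{2j}^{1/2}D_j^{1/2}\qquad(2b\le j\le L/2). \tag{8}$$

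Let $\chi$ be an additive character of $\mathbb Q_p$ with kernel $\mathbb Z_p$. For $\xi\in\mathbb Z_p^{n+1}$, the map $a\mapsto\chi(p^{-2j}\xi\cdot\psi(a))$ is a character of $\mathbb Z^d$. It therefore equals $a\mapsto e(a\cdot y_\xi)$ for some $y_\xi\in\mathbb T^d$.

Fix $x\in\mathbb T^d$, and put $g_\tau(\xi)=f_\tau(x+y_\xi)$ for each $j$-cap $\tau$. These functions have two properties.

- By (6), $|g_\tau|$ is invariant under $\mathbb Z_p\nu(t(a))$ for any $a\in\tau$.
- Two points of $A$ have the same $\psi\bmod p^{2j}$ exactly when they lie in the same $2j$-cap. By Parseval's identity, $\sum_{\tau\subset\omega_l}\|g_\tau\|_2^2=G_{l,2j}(x)$.

Let $s=rn/(n+1)$, so that $s=3$ or $8/3$. In both cases $1/s=\frac12(\frac12+\frac1r)$. Put $W_l=\sum_{\tau\subset\omega_l}\|g_\tau\|_s^2$. Omitting zero terms, Jensen's inequality gives
$$\Big(\sum_{\tau\subset\omega_l}|g_\tau|^2\Big)^{s/2}\le W_l^{s/2-1}\sum_{\tau\subset\omega_l}\|g_\tau\|_s^{2-s}|g_\tau|^s.$$
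The right side has integral $W_l^{s/2}$. Lemma 7, with $c=2b$, now yields
$$\int\prod_lG_{l,j}(x+y_\xi)^{r/(2n+2)}\,d\xi\le p^{4b}\prod_lW_l^{r/(2n+2)}.$$

By Hölder's inequality and Cauchy–Schwarz,
$$W_l\le G_{l,2j}(x)^{1/2}R(x)^{1/2},\qquad R(x)=\sum_\tau\|g_\tau\|_r^2.$$
Minkowski's inequality and translation invariance give $\|R\|_{r/2}\le D_j^2$. Integrating in $x$ and applying Cauchy–Schwarz, we get $M_j^r\le p^{4b}M_{2j}^{r/2}D_j^{r/2}$. This proves (8).

### Step 3: iteration

By (5), $D_j\le p^{-\varepsilon j}\Lambda$ for $j\le L/2$. Apply (8) at $j=2b,4b,\dots,2^Tb$. Each application contributes a factor $p^{-\varepsilon b}$ to the bound for $M_{2b}$, so
$$M_{2b}\le p^{2b-\varepsilon bT}\Lambda<p^{-9b}\Lambda.$$
This contradicts (7). ∎

## 4. Proof of Proposition 5

We use the Guth–Katz theorem [GK] in the positive characteristic form proved by Kollár [K].

> There are absolute constants $c,C>0$ with the following property. Let $N\le cp^2$. Consider at most $N$ lines in $\mathbb P^3(\overline{\mathbb F}_p)$, with at most $2\sqrt N$ in any plane or irreducible quadric. Then at most $CN^{3/2}$ points lie on two or more of the lines.

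In this section, a *surface* means a plane or an irreducible quadric over $\overline{\mathbb F}_p$.

**Lemma 8.** *Let $\mathcal L,\mathcal M$ be disjoint sets of lines defined over $\mathbb F_p$, with $|\mathcal L|\le N_1$, $|\mathcal M|\le N_2$ and $N_1\le N_2$. There are at most $\sqrt{N_1}$ surfaces whose union contains all but $O(N_1^{1/2}N_2)$ of the points lying on a line of each set.*

*Proof.* These points are rational, so there are at most $2p^3$ of them. We may therefore assume $2N_1\le cp^2$.

While some surface contains more than $\sqrt{N_1}$ remaining lines of $\mathcal L$, select it and remove those lines. At most $\sqrt{N_1}$ surfaces are selected. It remains to count the points on the surviving lines $\mathcal L'$.

Split $\mathcal M$ into $O(N_2/N_1)$ groups of size at most $N_1$, and perform the same removal within each group. By the quoted theorem, the survivors of a group meet $\mathcal L'$ in $O(N_1^{3/2})$ points.

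Suppose a surface removed $k$ lines from the group. The lines of $\mathcal L'$ not contained in it meet it in at most $2N_1$ points. Those contained in it meet the $k$ lines in at most $k\sqrt{N_1}$ points. Thus the removed lines contribute at most $3N_1^{3/2}$ points per group. Summing over the groups proves the lemma. ∎

**Setup.** Take $h,f,g$ as in (4), supported on $\Gamma$. Every contributing pair has $\pi(x)\ne\pi(y)$. Colour the matrices randomly with two colours, and restrict $f$ to one colour and $g$ to the other. At a cost of a factor four, we may thus assume that the supports of $f$ and $g$ have disjoint images under $\pi$.

Let $\eta,F,G$ be the pushforwards under $\pi$ of $h^3,f^{3/2},g^{3/2}$. Each has mass at most one. Let $B'$ be the maximum in the proposition, and define a measure on pairs of matrices by
$$\mu(X,Y)=\frac1{B'}\sum_{\pi(x)=X,\ \pi(y)=Y}h(x-y)f(x)g(y).$$
For any sets of matrices $\mathcal X,\mathcal Y$ and any subset $W$ of a null plane,
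$$\mu\{X\in\mathcal X,\ Y\in\mathcal Y,\ X-Y\in W\}\le\eta(W)^{1/3}F(\mathcal X)^{2/3}G(\mathcal Y)^{2/3}. \tag{9}$$
We must show that $\mu$ has mass $O((\log p)^3)$.

Identify $X$ with the line $\{[v:Xv]:v\ne0\}$ in $\mathbb P^3$. Two such lines meet exactly when $\det(X-Y)=0$. So each pair in the support of $\mu$ meets in a unique point $P=[\lambda:X\lambda]$.

Let $F(P)$ and $G(P)$ be the masses of the lines through $P$, and put $\eta(P)=\eta\{U:U\lambda=0\}$. Each line has one point over each $[\lambda]\in\mathbb P^1$, and each rank one matrix has one kernel. Hence
$$\sum_P\eta(P)F(P)\le1. \tag{10}$$

By (9), the points with $\min(F(P),G(P))<p^{-5}$ contribute $O(1)$. Divide the other points into $O((\log p)^2)$ classes $\mathcal P$ on which
$$\sigma\le F(P)<2\sigma,\qquad\sigma'\le G(P)<2\sigma'.$$
It suffices to show that each class contributes $O(\log p)$. By symmetry, assume $\sigma\ge\sigma'$.

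For any sets $\mathcal X_P,\mathcal Y_P$ of lines through $P$, (9), (10) and Hölder's inequality give
$$\sum_{P\in\mathcal P}\mu(\mathcal X_P\times\mathcal Y_P)\le\sigma^{-1/3}\Big(\sum_{P\in\mathcal P}F(\mathcal X_P)G(\mathcal Y_P)\Big)^{2/3}. \tag{11}$$

Sample $N_1=\lceil5\sigma^{-1}\log p\rceil$ lines independently in proportion to $F$, and $N_2=\lceil5\sigma'^{-1}\log p\rceil$ lines in proportion to $G$. By the union bound, with positive probability every point of $\mathcal P$ lies on a line of each sample. Lemma 8 gives surfaces $Z_1,\dots,Z_J$, with $J\le\sqrt{N_1}$, containing all but $O(N_1^{1/2}N_2)$ points of $\mathcal P$.

**Points outside the surfaces.** These have $\sum F(P)G(P)\ll\sigma^{1/2}(\log p)^{3/2}$. By (11), they contribute $O(\log p)$.

**Lines leaving a surface.** For each remaining point, let $i(P)$ be the least index with $P\in Z_{i(P)}$. On any line, there are at most $2J$ points $P$ for which the line is not contained in $Z_{i(P)}$.

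Apply (11) with $\mathcal X_P$ the lines through $P$ not contained in $Z_{i(P)}$, and $\mathcal Y_P$ all the lines through $P$. Then apply it with the roles reversed. In both cases the inner sum is at most $4J\sigma\ll(\sigma\log p)^{1/2}$. These pairs therefore contribute $O(\log p)$.

**Pairs within a surface.** In each remaining pair, both lines lie in $Z_{i(P)}$. Neither lies in an earlier surface, because $P$ does not. Let $\mathcal X_i$ be the set of matrices whose line is first contained in $Z_i$. These sets are disjoint, so by Cauchy–Schwarz it suffices to prove
$$\mu(\mathcal X_i\times\mathcal X_i)\le2\big(F(\mathcal X_i)G(\mathcal X_i)\big)^{2/3}. \tag{12}$$

If $Z_i$ is a plane or a cone, any two of its lines meet. By polarization, the differences of elements of $\mathcal X_i$ span a subspace on which the determinant vanishes. This subspace lies in a null plane, and (9) gives (12).

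If $Z_i$ is a smooth quadric, split $\mathcal X_i$ into its two rulings $\mathcal X',\mathcal X''$. Only pairs from opposite rulings contribute. The map $(X,Y)\mapsto X-Y$ is injective on $\mathcal X'\times\mathcal X''$. To see this, suppose $X-Y=X'-Y'=D$ and put $U=X-X'$. Lines of opposite rulings meet, so
$$\det D=\det(D+U)=\det(D-U)=0.$$
Hence $\det U=0$. The lines $X$ and $X'$ meet and belong to the same ruling, so $X=X'$.

Now apply (9) to single pairs and sum by Hölder's inequality. By injectivity, the values $\eta(X-Y)$ sum to at most one, and so
$$\mu(\mathcal X'\times\mathcal X'')\le\big(F(\mathcal X')G(\mathcal X'')\big)^{2/3}.$$
The same holds with the rulings exchanged. This proves (12). ∎

## 5. Proof of Proposition 4 for $B$

Here $n=2$. We use Shannon entropy $H$ and mutual information $I$, with logarithms to base $p$. We need the standard inequality
$$I(X;U_1,\dots,U_k)\le\sum_iI(X;U_i), \tag{13}$$
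valid when the $U_i$ are conditionally independent given $X$. By *copies over $X$* we mean copies that share the value of $X$ and are conditionally independent given it.

### Deficits

Let $\Gamma=\psi^{-1}(\mathbb Z_p^3)$. An *edge* is a finitely supported random pair $(x,y)\in\Gamma^2$ with $a=x-y\in A$. Put $\theta=t(a)$. Write $\theta_j,x_j,y_j$ for the reductions of $\theta,\psi(x),\psi(y)$ modulo $p^j$.

The *deficit* of an edge is
$$\Delta=3\log B(A)-\big[3H(x,y)-2H(x)-2H(y)-H(a)\big].$$
Its infimum over all edges is zero, by the usual entropy duality (compare [CC]). Indeed, by Gibbs' inequality, the logarithm of the sum in (4) is the maximum over edges of
$$H(x,y)+\mathbb E\log\big(h(a)f(x)g(y)\big).$$
For a fixed edge, the maximum of the expectation over normalized $h,f,g$ is $-\frac13H(a)-\frac23H(x)-\frac23H(y)$.

If $Z$ is a function of $(x,y)$, the average deficit after conditioning on $Z$ is $\Delta+c(Z)$, where
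$$c(Z)=2H(Z|x)+2H(Z|y)-H(Z)-I(a;Z)\le3H(Z).$$
Suppose that the conclusion of Proposition 4 fails. If $Z$ determines a coordinate of $\theta_j$, with $1\le j\le L/2$, then every conditioned edge has deficit at least $\varepsilon j$. Therefore
$$\varepsilon j\le\Delta+c(Z). \tag{14}$$

Choose $\delta>0$ small in terms of $\varepsilon$. Then choose $j_1,j_2,j_3,j_4,L$ in this order, each sufficiently large in terms of the earlier parameters. All constants below are independent of $p$. We start with an edge of deficit at most one and contradict (14).

### A splitting procedure

Let $\mathcal F$ be a finite family of subsets of $\mathbb Z_p^2$. An edge of deficit $O_\delta(1)$ can be conditioned so that its deficit is still $O_\delta(1)$, uniformly in $\mathcal F$, and one of the following holds.

- *Concentrated case:* $\theta$ lies in a member of $\mathcal F$ determined by $x$.
- *Spread case:* $\mathbb E\max_{\ell\in\mathcal F}\mathbb P(\theta\in\ell\mid x)\le2\delta$.

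To see this, fix a value of $x$. Successively select members of $\mathcal F$ having conditional mass greater than $\delta$ outside those already selected. The process stops after at most $1/\delta$ selections. Let $Z$ be the index of the first selected set containing $\theta$, or zero if there is none. Then $c(Z)=O_\delta(1)$.

If $\mathbb P(Z=0)\ge1/2$, condition on $Z=0$. Otherwise condition on the nonzero value of $Z$ with least deficit. Since deficits are nonnegative, the new deficit is at most $2(\Delta+c(Z))$.

By convexity, the spread condition remains true when $x$ is replaced by any function of $x$.

A *$j$-strip* is the preimage in $\mathbb Z_p^2$ of a line $\{\theta^0+sv\}$ in $(\mathbb Z/p^j)^2$, where $v\not\equiv0\pmod p$. Its *direction* is the projective class of $v$.

### Step 1: the edge cannot be spread over $j_3$-strips

Suppose it is. Let $j_4\le j\le L/2$, and define
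$$V_j=\{v\in p^j\mathbb Z_p^3:\nu(\theta)\cdot v\equiv0\ (\mathrm{mod}\ p^{2j})\},\qquad\Pi_j=(\theta_j,\ \psi(x)+V_j).$$
The lattice $V_j$ depends only on $\theta_j$. By (6), so does the coset $\psi(a)+V_j$. Thus $\Pi_j$ is determined by $\theta_j$ together with either $x$ or $y$. It also determines $x_j$. Put
$$h_j=H(x_j),\qquad b_j=H(\theta_j|y),\qquad u_j=I(x_{2j};\Pi_j).$$
Since $H(\Pi_j|x)\le H(\theta_j)\le I(a;\Pi_j)$, we have
$$c(\Pi_j)\le2b_j-I(x;\Pi_j)\le2b_j-u_j. \tag{15}$$
Also,
$$h_{2j}-u_j=H(x_{2j}|\Pi_j)\ge H(\theta_{2j}|\theta_j,y)=b_{2j}-b_j. \tag{16}$$

Take three copies of the edge over $x_{2j}$, marked by superscripts. Outside an event of probability $2\delta$, we have $\theta^2-\theta^1=p^iv$ with $i<j_3$ and $v\not\equiv0\pmod p$. Outside a further event of probability $2\delta$, the point $\theta^3$ avoids the $j_3$-strip through $\theta^1$ in direction $v$.

When both hold, the vectors $\nu(\theta^1),\nu(\theta^2),\nu(\theta^3)$ have determinant of valuation less than $2j_3$. The three values of $\Pi_j$ then leave at most $p^{2j_3}$ possibilities for $x_{2j}$. In all cases they leave at most $p^{3j}$. Hence
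$$H(x_{2j}\mid\Pi_j^1,\Pi_j^2,\Pi_j^3)\le2j_3+12\delta j\le13\delta j.$$
Applying (13) conditionally on $x_j$ gives
$$h_{2j}-h_j\le3(u_j-h_j)+13\delta j. \tag{17}$$

Let $\bar h,\bar b,\bar u$ be the averages of $h_j/j,\ b_j/j,\ u_j/j$ over $j=2^ij_4$ with $0\le i<\lceil1/\delta\rceil$. Since $0\le h_j,b_j\le3j$, the averages of $h_{2j}/j$ and $b_{2j}/j$ are $2\bar h+O(\delta)$ and $2\bar b+O(\delta)$. So (16) and (17) give
$$2\bar h\ge\bar u+\bar b-O(\delta),\qquad3\bar u\ge4\bar h-O(\delta).$$
It follows that $\bar u\ge2\bar b-O(\delta)$. By (15), some $j\ge j_4$ has $c(\Pi_j)\le O(\delta j)$. This contradicts (14).

The map $(x,y)\mapsto(-y,-x)$ preserves $a$ and the deficit, so the same argument applies to $y$. After splitting twice, we may therefore assume that $\Delta=O_\delta(1)$ and
$$\theta\in\ell_x\cap\ell'_y,$$
where $\ell_x$ and $\ell'_y$ are $j_3$-strips determined by $x$ and by $y$ respectively. Condition on whether their directions agree modulo $p^{j_2}$, keeping the outcome with smaller deficit.

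### Step 2: the directions cannot differ

Suppose they differ. Condition on both directions modulo $p^{j_2}$. For some choice of their values, the deficit is $O(j_2)$.

Put $j=j_3$, and take two copies $(x,y),(x',y')$ over $\theta_j$. The strips $\ell_x$ and $\ell'_{y'}$ share at most $p^{j_2}$ residues modulo $p^j$, one of which is $\theta_j$. By (13),
$$H(\theta_j)-j_2\le I(\theta_j;x,y')\le I(\theta_j;x)+I(\theta_j;y).$$
This says that $c(\theta_j)\le2j_2$, which contradicts (14).

### Step 3: the directions cannot agree

Suppose they agree. Then $\ell_x$ and $\ell'_y$ lie in a common $j_2$-strip $Z$. This strip is determined by $x$ and also by $y$, so $c(Z)\le0$. Put $j=j_2$. After conditioning on $Z$, we still have $\Delta=O_\delta(1)$, and
$$\theta\equiv\theta^0+sv\pmod{p^j}$$
with $\theta^0$ and $v$ fixed.

If a coordinate of $v$ were divisible by $p^{j_1}$, a coordinate of $\theta_{j_1}$ would be constant, contradicting (14). One coordinate of $v$ is a unit. Hence $q(v)$ has valuation less than $j_1$.

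Apply the splitting procedure to the residue classes modulo $p^{j_1}$. In the concentrated case $H(\theta_{j_1}|x)=0$, so $c(\theta_{j_1})\le0$. This again contradicts (14).

In the spread case, take two copies over $x_j$. With probability at least $1-2\delta$, their parameters satisfy $s\not\equiv s'\pmod{p^{j_1}}$. The difference
$$y'_j-y_j=\psi(a)-\psi(a')\bmod p^j$$
determines both $s-s'$ and $(s^2-s'^2)q(v)$ modulo $p^j$. When $s\not\equiv s'\pmod{p^{j_1}}$, it therefore leaves at most $p^{2j_1}$ possibilities for $s$. Together with $y_j$, the value of $s$ determines $x_j$. By (13),
$$H(x_j)-2I(x_j;y_j)\le H(x_j|y_j,y'_j)\le2j_1+6\delta j.$$

Finally, take $Z=(x_j,y_j)$, which determines $\theta_j$. We have $I(a;Z)\ge H(x_j-y_j)\ge H(y_j|x_j)$. Hence
$$
\begin{aligned}
c(Z)&\le H(y_j|x_j)+2H(x_j|y_j)-H(x_j,y_j)\\
&=H(x_j)-2I(x_j;y_j)\le2j_1+6\delta j.
\end{aligned}
$$
This contradicts (14), and completes the proof of Proposition 4. ∎

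## 6. Proof of Theorem 3

Put $N=|A|$ and $R(u)=\#\{a\in A:a-u\in A\}$. For $u\ne0$, the points counted by $R(u)$ lie in the hyperplane $H_u=\{x:2x\cdot u=|u|^2\}$. We use three published facts.

1. For distinct nonzero $u,u'\in A-A$, we have $|A\cap H_u\cap H_{u'}|\le\kappa$, where $\kappa\ll m^\varepsilon$. This is [M, Lemma 3.4].
2. For $K\ge1$,
$$\sum_{R(u)>K}R(u)^2\ll m^\varepsilon(N^4K^{-5}+N^2).$$
This follows by dyadic summation from [M, Proposition 6.1], applied to $A\cup(-A)$.
3. For $1\le K\le N$, any $N$ points in $\mathbb R^3$ can be partitioned into $O(K)$ classes of size $O(N/K)$ so that each sphere or plane meets, without containing, only $O_\varepsilon(K^{2/3+\varepsilon})$ classes. This is a case of the partition theorem of Agarwal and Matoušek [AM].

By stereographic projection, the third fact applies to $A$ and the hyperplanes $H_u$. Take $K=N^{2/5}$, and let $A_i$ be the classes. Write $R=\sum_iR_i$, where $R_i(u)$ counts only the points $a\in A_i$. For $u\ne0$, we split this sum into three parts and bound the sum of squares of each.

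The classes of size at most $\kappa$ have a union $A_0$ of size $O(\kappa K)$. Their part has sum of squares at most $|A_0|^2N\ll\kappa^2N^2$.

A larger class lies in at most one $H_u$, by the first fact. So the part coming from larger classes contained in $H_u$ has sum at most $N$, and sum of squares at most $N^2$.

For each $u$, only $O(K^{2/3+\varepsilon})$ other classes contribute. Cauchy–Schwarz now gives
$$E_2(A)\ll\kappa^2N^2+K^{2/3+\varepsilon}\sum_{i,u}R_i(u)^2.$$
Let $\rho(v)$ count the ordered pairs in a common class with difference $v$. Then $\rho\le R$ and $\sum_v\rho(v)\ll N^2/K$. By the second fact,
$$\sum_{i,u}R_i(u)^2=\sum_v\rho(v)R(v)\le K\sum_v\rho(v)+\sum_{R(v)>K}R(v)^2\ll m^\varepsilon N^2.$$
After adjusting $\varepsilon$, we obtain $E_2(A)\ll m^\varepsilon N^{2+4/15}$.

For higher energies, let $g_s$ be the $s$-fold convolution of $1_A$. By Cauchy–Schwarz, Theorem 2, and Cauchy–Schwarz again,
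$$E_{s+1}(A)\le N^{(s+1)/2}\|1_A*g_s\|_3^{3/2}\ll m^\varepsilon N^{(s+2)/2}\sum g_s^{3/2}\le m^\varepsilon N^{s+1}E_s(A)^{1/2}.$$
So the excess of the exponent over $2s-2$ halves at each step. ∎
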